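\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\numberwithin{equation}{section}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{notation}[thm]{Notation}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\Lie}{\mathcal L}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ima}{Im}

\begin{document}

\title{A rigid complex structure on $S^6$ without divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that $S^6$ carries a complex structure $X$ which contains
no compact complex surface, has no twisted holomorphic tensor fields,
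and satisfies $H^1(X,TX)=0$. In particular the two vanishing statements
in the program of Huckleberry, Kebekus and Peternell hold on $X$, and
$TX$ is stable for every Gauduchon metric. The manifold $X$ is a
deformation of a complex six-sphere with a $\C^*$-action and a Hopf
surface, built from an automorphism of a K3 surface by a variant of a
construction of Viaclovsky. A resonance among the multipliers of the
Hopf surface produces an unobstructed deformation which destroys both
the surface and the action.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns a question left by the recent solution of Hopf's
problem: how much holomorphic geometry must a complex structure on
$S^6$ have?

The first such structure was found by Alp\"oge and Claude \cite{AC26};
see Engel \cite{Eng26} for a geometric account. Like the later examples
of \cite{LR26,Via26a,Via26b}, it is fibered in tori over $\PP_1$, and
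the Kuranishi spaces of such fibrations can have arbitrarily large
dimension \cite{Via26b}. Viaclovsky \cite{Via26c} then constructed
examples of algebraic dimension zero. These contain a Hopf surface,
admit a $\C^*$-action and depend on a continuous parameter. So all of
these structures contain divisors and carry a holomorphic foliation.

At a time when no example was expected to exist, Huckleberry, Kebekus
and Peternell \cite{HKP00} studied group actions on a complex
six-sphere $X$. Their work was the first step in a program to prove
that $TX$ is stable, by way of the statements
\begin{description}
\item[(A)] $H^0(X,TX\otimes M)=0$ for every line bundle $M$;
\item[(B)] $H^0(X,\Omega^1_X\otimes M)=0$ for every line bundle $M$.
\end{description}
They obtained (B) under the assumption that $X$ has no curves, and
Peternell \cite{Pet26} has recently taken up stability again under the
same assumption. In each of the examples above, (A) or (B) fails.

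We show that the situation envisaged in \cite{HKP00} does occur, and in
a strong form. For a representation $\rho$ of $GL_3(\C)$, let
$\rho(TX)$ denote the associated tensor bundle.

\begin{thm}\label{main}
There is a complex manifold $X$, diffeomorphic to $S^6$, with the
following properties.
\begin{enumerate}
\item $X$ contains no compact complex surface.
\item $H^0(X,\rho(TX)\otimes M)=0$ for every line bundle $M$ and every
irreducible representation $\rho$ of dimension greater than one. In
particular, \textup{(A)} and \textup{(B)} hold.
\item $X$ is infinitesimally rigid: $H^1(X,TX)=0$.
\end{enumerate}
\end{thm}

Thus $X$ has no meromorphic functions other than constants, no vector
fields, and no foliations or webs, even singular ones. Every small
deformation of $X$ is biholomorphic to $X$.

\begin{cor}
The bundle $TX$ has no coherent subsheaf of rank $1$ or $2$. For every
Gauduchon metric it is stable and carries a Hermite--Einstein
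connection, whose holonomy group is $U(3)$.
\end{cor}

\begin{proof}
The determinant of a subsheaf of rank $r$ gives a non-zero section of
some $\Lambda^rTX\otimes M$. Hence there is none with $r=1,2$, and the
connection exists by \cite{LY87}. Its holonomy group is connected. If
it did not contain $SU(3)$, it would preserve a line in an irreducible
representation of dimension greater than one. This would give a
holomorphic line subbundle of some $\rho(TX)$. Finally the holonomy is
not $SU(3)$, since $K_X$ is non-trivial (proposition~\ref{elim}).
\end{proof}

Two classical manifolds inherit complex structures from $X$. The
blow-up $X_x$ at a point $x$ is diffeomorphic to $\PP_3$; see
\cite{Hir54,HKP00}. The bundle $\PP(TX)$ is diffeomorphic to the
quadric $Q_5$, and Peternell \cite[Remark 4.7]{Pet26} asks whether
$Q_5$ has a complex structure of algebraic dimension zero.

\begin{cor}\
\begin{enumerate}
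\item The family $(X_x)_{x\in X}$ of complex structures on $\PP_3$ is,
at each point of $X$, the Kuranishi family of its fiber.
\item The manifold $Q_5$ has a complex structure without divisors.
\end{enumerate}
\end{cor}

\begin{proof}
We have $H^i(X_x,TX_x)=H^i(X,TX\otimes\mathfrak m_x)$. As $H^0(X,TX)$
and $H^1(X,TX)$ vanish, the connecting map $T_xX\to H^1(X_x,TX_x)$ is
bijective, and this is the Kodaira--Spencer map of the family. A
divisor in $\PP(TX)$ is given by a section of some
$\Sym^k\Omega_X^1\otimes M$ with $k>0$ or $M$ non-trivial, and there is
no such section.
\end{proof}

Our starting point is taken from \cite{Via26c}. The quotient
construction of section~\ref{sect:V}, which develops that of
\cite{Eng26}, is due to Viaclovsky. So is the idea of applying it to a
K3 automorphism of McMullen and then replacing an elliptic curve by a
Hopf surface, an operation which goes back to Tsuji \cite{Tsu84}. We
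perform this replacement in a different range of exponents and at a
resonant value of the parameter. The new part is the deformation theory
of the resulting manifold. Its model is the familiar jump of the complex
structure at a resonant Hopf surface.

\section{Setup and general results}\label{sect:setup}

\subsection{Setup and outline of proof}

In section~\ref{sect:V} we recall the construction of a compact
threefold $V$ with a $\C^*$-action, and compute its tensor fields and
two of its cohomology groups. In section~\ref{sect:Y} an elliptic curve
$E\subset V$ is replaced by a Hopf surface $H$. The result is a complex
structure $Y$ on $S^6$ to which the action extends.

Section~\ref{sect:methods} contains the main methods. They show that
the weights of $\C^*$ on $H^2(Y,TY)$ are at most $1$, and that there is
a class $\xi\in H^1(Y,TY)$ of weight $1$ along which $H$ does not
deform. The obstructions to integrating $\xi$ have weight at least $2$,
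so they vanish. The manifold $X$ is a nearby fiber of the resulting
family. Parts (1) and (2) of theorem~\ref{main} are proved in
section~\ref{sect:elim}, and part (3) in section~\ref{sect:rigid}. Two
lemmas on the K3 automorphism require calculations, which are postponed
to section~\ref{sect:local}.

\subsection{Line bundles, tensors and weights}

If $H^1(Y,\Z)=H^2(Y,\Z)=0$, then $\Pic(Y)=H^1(Y,\cO)$ is a vector
space, so $K_Y^s$ is defined for all $s\in\C$. The same holds for the
relative canonical bundle of a family of such manifolds over a disk. A
local frame $\Omega$ of $K_Y$ has powers $\Omega^s$, defined up to
constant factors. Their Lie derivatives are
$$
\Lie_\eta\Omega^s=s\,(\dv\eta)\,\Omega^s,\qquad\text{where }
\Lie_\eta\Omega=(\dv\eta)\,\Omega .
$$

After tensoring with a power of the determinant, an irreducible
representation of $GL_3$ has highest weight $(k_1,k_2,0)$. We then call
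it \emph{reduced}. The reduced representations correspond bijectively
to the irreducible representations of $SL_3$.

If $v$ generates a $\C^*$-action, \emph{weights} are eigenvalues of
$\Lie_v$. By averaging over $S^1$, a cohomology class of weight $n$ on
a compact manifold has a representative of weight $n$, and an exact
form of weight $n$ has a primitive of weight $n$.

\subsection{The K3 surface}

We use McMullen's automorphism of entropy $\log\lambda_{18}$.

\begin{thm}[\cite{McM16}]\label{McM}
There is a projective K3 surface $S$ with an automorphism $G$ whose
characteristic polynomial on $H^2(S,\Z)$ is the product of
$x^4-x^2+1$ and the Salem polynomial
$$
x^{18}-x^{17}+x^{16}-x^{15}-x^{12}+x^{11}-x^{10}+x^9-x^8+x^7-x^6-x^3+x^2-x+1 .
$$
\end{thm}

The product takes the value $-1$ at $x=1$. Hence $1-G^*$ is invertible
on $H^2(S,\Z)$, and no curve is invariant under a power of $G$. Let
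$\omega$ be a non-zero holomorphic $2$-form and write
$G^*\omega=\delta\omega$. Since $S$ is projective, $\delta$ is a root
of unity, hence a primitive $12$th root. It follows that the
transcendental lattice has rank $4$ and that
\begin{equation}\label{noeigen}
\delta\text{ and }\delta^{-1}\text{ are not eigenvalues of }G^*
\text{ on }H^{1,1}(S).
\end{equation}
Replacing $G$ by $G^{-1}$ if necessary, we assume that
$$
\delta=e^{2\pi i\theta},\qquad
\theta\in\{\tfrac7{12},\tfrac{11}{12}\}.
$$

\begin{lem}[saddle point lemma]\label{saddle}
The automorphism $G$ has a fixed point $p$ at which the eigenvalues of
$dG$ satisfy $|\lambda_1|>1>|\lambda_2|$.
\end{lem}

The proof is given in section~\ref{sect:local}. We fix such a point.

\begin{lem}\label{CL}
There are a smooth rational curve $C\subset S$ with $p\notin C$ and a
line bundle $L$ with $G^*L\cong L\otimes\cO(C)$. The class $c_1(L)$ is
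primitive, and it is orthogonal to some K\"ahler class.
\end{lem}

\begin{proof}
The N\'eron--Severi lattice has rank $18$, and its discriminant group
has at most $4$ generators. By \cite[Cor.~1.13.5]{Nik80} it has a
hyperbolic plane and $E_8(-1)$ as orthogonal summands. So $S$ has an
elliptic fibration with a fiber of type $\mathrm{II}^*$. This fiber
contains two disjoint smooth rational curves, and one of them misses
$p$. The map $G^*-1$ is invertible on the N\'eron--Severi lattice,
which gives $L$. Its class is primitive because that of $C$ is.

If $A$ is ample, then $A\cdot(G^*)^kL$ increases by at least $1$ when
$k$ increases by $1$. Thus $L$ has positive degree on some ample class
and negative degree on another. A convex combination of the two is
orthogonal to $L$.
\end{proof}

\section{The quotient threefold $V$}\label{sect:V}

\subsection{Construction and topology}

Let $f$ be a section of $G^*L\otimes L^{-1}$ with divisor $C$. It is
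determined by the number $q=f(p)\in\C^*$, and we always take $|q|$
small. It defines a holomorphic self-map of the total space of $L$,
$$
\varphi:L\to L,\qquad L_x\ni z\mapsto f(x)z\in L_{G(x)} .
$$
Let $P$ be the complement of the zero section in $L$. Consider the
smooth threefold
$$
W=\{(a,a')\in G^*L\oplus L^{-1}:\ aa'=f\},\qquad \pi:W\to S .
$$
There are two open embeddings $\iota',\iota'':P\to W$. For $z\in L_x$,
the point $\iota'(z)$ lies over $x$ and has $a'=z^{-1}$. The point
$\iota''(z)$ lies over $G^{-1}(x)$ and has $a=z$. Away from $C$ we have
$\iota'=\iota''\circ\varphi$.

Let $V$ be the quotient of $W$ by the relation
$\iota'(z)\sim\iota''(z)$. By \cite[Prop.~2.1]{Via26c}, $V$ is a
compact complex manifold and $W\to V$ is a local biholomorphism.
Moreover, for a Hermitian metric on $L$, the manifold $V$ is obtained
from $\{|a|\le1,\,|a'|\le 1\}$ by gluing the two boundary components.
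Both are copies of the unit circle bundle of $L$.

The action $(a,a')\mapsto(ca,c^{-1}a')$ of $\C^*$ descends to $V$. Its
generator $v$ equals $z\partial_z$ on $P$. It vanishes exactly along
the curve $F=\{a=a'=0\}\cong C$. The fiber over $p$ gives an elliptic
curve $E=\C^*/q^{\Z}\subset V$, whose preimage in $P$ is the fiber
$P_p$. The form $\omega\wedge dz/z$ extends to a nowhere vanishing form
$\Omega$ on $W$. It descends to a multivalued form on $V$, whose
branches differ by powers of $\delta$.

The following is essentially contained in \cite[\S6]{Via26c}.

\begin{prop}\label{topV}
We have $\pi_1(V)=\Z$ and $\chi_{Top}(V)=2$. The group $H_2(V,\Z)$ is
generated by $[E]$.
\end{prop}

\begin{proof}
Since $c_1(L)$ is primitive, $P$ is simply connected and $H_2(P)$ is
the kernel $L^\perp$ of $c_1(L):H_2(S)\to\Z$. The complement of
$\iota'(P)$ in $W$ is a line bundle over $C$. So $W$ is simply
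connected, and the sequence of the pair reads
$0\to L^\perp\to H_2(W)\to\Z\to0$. It follows that
$\pi_*:H_2(W)\to H_2(S)$ is bijective. Therefore $\pi_1(V)=\Z$, and
the Mayer--Vietoris sequence gives
$$
H_2(V)=H_2(S)/(1-G_*^{-1})L^\perp .
$$
The unit circle of $L_p$ bounds a disk in the circle bundle, and this
disk projects to a class $b\in H_2(S)$ with $c_1(L)\cdot b=\pm1$.
Capping the annulus over $p$ with the two copies of the disk, we see
that $[E]$ is represented by $\pm(1-G_*^{-1})b$. As $1-G_*^{-1}$ is
invertible, this is a generator. Finally
$\chi_{Top}(V)=\chi_{Top}(F)=2$.
\end{proof}

\subsection{Tensor fields}

\begin{lem}\label{tensorP}\
\begin{enumerate}
\item Let $\rho$ be reduced. Then $H^0(P,\rho(TP))=0$ unless
$\rho=\Sym^k$ for some $k\ge0$. In that case the space is spanned by
$v^k$.
\item For $k\geq1$ the bundle $\Sym^kTP/(v^{k-1}\cdot TP)$ has no
non-zero section.
\end{enumerate}
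\end{lem}

\begin{proof}
The bundle $TP$ is the pull-back of the Atiyah extension
$0\to\cO_S\to\cA\to TS\to0$. The extension class is a non-zero multiple
of $c_1(L)\in H^1(S,\Omega^1_S)$. By means of $v$ and $\Omega$, the
structure group of $\cA$ is the stabilizer $SL_2\ltimes\mathfrak n$ of
a vector in $SL_3$, where $\mathfrak n\cong\C^2$. Hence $\rho(\cA)$ is
filtered with graded pieces that are sums of bundles $\Sym^jTS$.

A section on $P$ has a Laurent expansion along the fibers. Its part of
weight $n$ lies in $H^0(S,\rho(\cA)\otimes L^{-n})$. Give $S$ the
Ricci-flat metric in a K\"ahler class orthogonal to $c_1(L)$. Then
$\Sym^jTS\otimes L^{-n}$ is Hermite--Einstein of slope zero, so its
holomorphic sections are parallel. The holonomy of $S$ is $SU(2)$, so
there are none unless $j=n=0$. This proves (2), where only $j\ge2$
occurs.

In (1) it follows that a non-zero section has weight $0$, and that its
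leading term for the filtration is an $SL_2$-invariant vector $e$ of
$\rho$. The obstruction to lifting $e$ one step further is the image of
the extension class under the $SL_2$-equivariant map
$\mathfrak n\to\rho$, $n\mapsto n\cdot e$. This map is zero or split
injective. Since the obstruction vanishes, it is zero. So $e$ is fixed
by $SL_2\ltimes\mathfrak n$, which contains a maximal unipotent
subgroup. Therefore $\rho=\Sym^k$ and $e$ is a multiple of $v^k$.
Subtracting this multiple from the section leaves zero, by the same
argument.
\end{proof}

\subsection{Cohomology}

\begin{prop}\label{cohV}
If $|q|$ is small enough, then $H^1(V,\cO)$ and
$H^1(V,\Omega^1_V\otimes K_V)$ have dimension at most $1$ and contain
only the weight $0$.
\end{prop}

\begin{proof}
Trivialize $K_W$ by $\Omega$, and let $\cB$ stand for $\cO$ or
$\Omega^1$. The pull-back $\beta\in H^1(W,\cB)$ of a class on $V$
satisfies
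\begin{equation}\label{glue}
\iota''^*\beta=\epsilon\,\iota'^*\beta\quad\text{in }H^1(P,\cB),
\end{equation}
with $\epsilon=1$ in the first case and $\epsilon=\delta^{\pm1}$ in the
second. If $\beta=0$, choose a primitive on $W$. Its failure to descend
to $V$ is an element of $H^0(P,\cB)$. By lemma~\ref{tensorP} this space
consists of the constants in the first case and is zero in the second.
So it suffices to find the solutions of \eqref{glue}, one weight $n$ at
a time. The maps $W\to S$ and $P\to S$ are affine. Thus the weight $n$
parts of the cohomology are computed on $S$, by the coherent sheaves of
sections of weight $n$.

\begin{description}
\item[$\boldsymbol{n\ge1}$] On $W$ these sheaves are generated by
$a^n$, respectively by $a^n\Omega^1_S$ and $a^{n-1}da$; note that
$a^{n+1}da'=a^ndf-fa^{n-1}da$. Hence the map $a:W\to L$ identifies them
with the sheaves $\cB_n$ of sections of weight $n$ on $L$, or
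equivalently on $P$. Since $a\circ\iota''=\mathrm{id}$ and
$a\circ\iota'=\varphi$, equation \eqref{glue} becomes
$\beta=\epsilon\varphi^*\beta$ in $H^1(S,\cB_n)$. We have
$$
\varphi^*z^n=f^nz^n,\qquad
\varphi^*(z^{n-1}Dz)=f^{n}z^{n-1}Dz+f^{n-1}z^n\nabla f,
$$
where $Dz$ and $\nabla f$ are covariant differentials. So on
$\cB_n$-valued $(0,1)$-forms on $S$, the operator $\varphi^*$ has
sup-norm at most $(c|q|)^n$, with $c$ independent of $n$ and $q$. If
$c|q|<1$, then $\beta$ has arbitrarily small representatives. By Serre
duality it is zero.

\item[$\boldsymbol{n\le-1}$] The same argument applies to
$a':W\to L^{-1}$, with $G^{-1}$ in place of $G$.

\item[$\boldsymbol{n=0}$] In the first case we get $H^1(S,\cO)=0$. In
the second case the sheaf is generated by $\Omega^1_S$ and $a'da$.
Contraction with $v$ shows that it is an extension of $\cO(-C)$ by
$\Omega^1_S$. As $H^0(\cO(-C))=H^1(\cO(-C))=0$, the class $\beta$ is
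the pull-back of a unique $\beta_0\in H^{1,1}(S)$. The kernel of
$H^{1,1}(S)\to H^1(S,\cA^*)$ is $\C c_1(L)$, so \eqref{glue} says that
$((G^{-1})^*-\epsilon)\beta_0\in\C c_1(L)$. By \eqref{noeigen} the
solutions form a line.
\end{description}
This proves both bounds.
\end{proof}

\section{The six-sphere $Y$}\label{sect:Y}

\subsection{The resonant parameter}

\begin{lem}[normal form]\label{nf}
There are coordinates $x_1,x_2$ centered at $p$, with
$\omega=dx_1\wedge dx_2$, and a linear fiber coordinate $z$ on $L$ such
that
$$
\varphi(z,x_1,x_2)=\bigl(e^{2\pi ib_0(I)}z,\ e^{2\pi ib_1(I)}x_1,\
e^{2\pi ib_2(I)}x_2\bigr),\qquad I=(x_1x_2)^{12}.
$$
Here the $b_j(I)$ are holomorphic near $I=0$, and
$b_1(I)+b_2(I)=\theta$.
\end{lem}

This is proved in section~\ref{sect:local}. We write $b_j$ for
$b_j(0)$. Then $e^{2\pi ib_2}=\lambda_2$, so $\Ima b_2>0$. Fix an
integer $\ell\ge4$ so large that proposition~\ref{cohV} applies to
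$q=\delta\lambda_2^\ell$, and take this value of $q$. We may choose the
logarithm $b_0$ so that
\begin{equation}\label{res}
b_0=\ell b_2+\theta-1 .
\end{equation}
For $j=1,2$ write $b_j(I)=\nu_j(I)+r_j(I)b_0(I)$ with $\nu_j(I)$ and
$r_j(I)$ real. At $I=0$ we find
\begin{equation}\label{nu}
\nu_2=\frac{1-\theta}{\ell},\qquad \nu_1=\theta-\nu_2,
\qquad\text{hence}\quad 0<\nu_j<\theta<1 .
\end{equation}
The argument rests on the resonance \eqref{res} and on the smallness of
the exponents in \eqref{nu}.

\subsection{Replacing $E$ by a Hopf surface}

Let $U_0$ be the quotient of $\{(z,x)\in\C^*\times\C^2:|I|<\varepsilon\}$
by the map in lemma~\ref{nf}. A neighborhood of $E$ in $V$ is
identified with a neighborhood of $\{x=0\}$ in $U_0$. Write
$z=e^{2\pi i\zeta}$ and introduce new coordinates $(\tau,y)$ by
\begin{equation}\label{coord}
\zeta=b_0(I)\tau,\qquad x_j=e^{2\pi ib_j(I)\tau}y_j .
\end{equation}
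Then $\varphi$ becomes the translation $\tau\mapsto\tau+1$. Put
$w=e^{2\pi i\tau}$, so that $I=(y_1y_2)^{12}w^{12\theta}$ with
$12\theta$ a positive integer. The translation $\zeta\mapsto\zeta+1$
becomes
$$
\Phi(w,y_1,y_2)=\bigl(e^{2\pi i/b_0(I)}w,\ e^{-2\pi ib_1(I)/b_0(I)}y_1,\
e^{-2\pi ib_2(I)/b_0(I)}y_2\bigr).
$$
This map preserves $I$ and is holomorphic across $w=0$. Its multipliers
there,
$$
\gamma=e^{2\pi i/b_0},\quad \alpha_j=e^{-2\pi ib_j/b_0},
\qquad\text{satisfy}\qquad |\gamma|>1,\quad|\alpha_j|=|\gamma|^{-\nu_j}<1 .
$$
For small $\varepsilon$, therefore, $\Phi$ acts freely and properly on
$\{(w,y):y\ne0,\ |I|<\varepsilon\}$. The quotient $U$ contains the Hopf
surface $H=\{w=0\}$, and $U\setminus H=U_0\setminus E$. The functions
\begin{equation}\label{R}
R_j=|x_j|\,|z|^{-r_j(I)}=|y_j|\,|w|^{\nu_j(I)}
\end{equation}
are invariant under $\varphi$ and $\Phi$. The sets
$\{R_1,R_2<\varepsilon'\}$ form a neighborhood basis of $E$ in $U_0$
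and of $H$ in $U$. Gluing one of them to $V\setminus E$, we obtain a
compact complex manifold
$$
Y=(V\setminus E)\cup H .
$$

From \eqref{coord} one computes
\begin{equation}\label{vOmega}
v=\frac{w\partial_w-b_1(I)y_1\partial_{y_1}-b_2(I)y_2\partial_{y_2}}{b_0(I)},
\qquad
\Omega=b_0(I)\,w^{\theta-1}\,dy_1\wedge dy_2\wedge dw .
\end{equation}
So the $\C^*$-action extends to $Y$. The field $v$ is tangent to $H$
and has no zero on it.

\begin{prop}
The manifold $Y$ is diffeomorphic to $S^6$.
\end{prop}

\begin{proof}
Removing $E$ from $V$ changes neither $\pi_1$ nor $H_2$. A meridian of
$H$ is the loop given by $\varphi$, which generates $\pi_1(V)$. Hence
$Y$ is simply connected. In the exact sequence
$$
H_2(Y\setminus H)\to H_2(Y)\to H_0(H)\to H_1(Y\setminus H)
$$
the last map is bijective. By proposition~\ref{topV}, $H_2(Y)$ is then
generated by a push-off of $E$. This lies in a tubular neighborhood of
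$H\approx S^1\times S^3$, so $H_2(Y)=0$. Since
$\chi_{Top}(Y)=\chi_{Top}(V)=2$, duality shows that $Y$ is a homotopy
sphere. Every homotopy $6$-sphere is standard \cite{KM63}.
\end{proof}

\begin{lem}\label{tensorY}
Let $\rho$ be reduced and $s\in\C$. If $\rho(TY)\otimes K_Y^s$ has a
non-zero section $\sigma$, then $\rho=\Sym^k$ and $\sigma$ is a
constant multiple of $v^k\Omega^s$.
\end{lem}

\begin{proof}
Pull $\sigma/\Omega^s$ back to the simply connected manifold
$P\setminus P_p$. It extends to $P$ by Hartogs' theorem, and
lemma~\ref{tensorP} applies.
\end{proof}

\section{Main methods for the cohomology of $Y$}\label{sect:methods}

\begin{notation}
Let $N=\cO(H)|_H$ be the normal bundle of $H$, and let
$\tilde H=\C^2\setminus\{0\}$ be its universal cover. For a class
$\xi\in H^i(Y,TY)$, its image in $H^i(H,N)$ is written $\bar\xi$.
\end{notation}

\subsection{The polar part argument}

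\begin{prop}[polar part argument]\label{polar}
Let $\cB$ be one of the bundles $\cO_Y$, $TY$ and
$\Omega^1_Y(\log H)\otimes K_Y$. Then $H^0(H,\cB|_H\otimes N^m)=0$ for
all $m\ge1$.

Consequently, let $\eta_i$ be meromorphic sections of $\cB$ on the
members of a finite open cover of $Y$, with poles only along $H$. If
the differences $\eta_j-\eta_i$ have poles of order at most $m_0\geq0$,
then so do the $\eta_i$.
\end{prop}

\begin{proof}
Each $\cB|_H\otimes N^m$ is filtered by line bundles which are
generated on $\tilde H$ by $w^{-m}$ times one of
$$
1,\qquad\partial_w,\qquad\partial_{y_j},\qquad
\frac{dw}{w}\otimes(dy_1\wedge dy_2\wedge dw),\qquad
dy_j\otimes(dy_1\wedge dy_2\wedge dw).
$$
The map $\Phi^*$ multiplies these generators by constants, of modulus
at most
$$
|\gamma|^{-m},\qquad|\gamma|^{-m-1},\qquad|\gamma|^{\nu_j-m},\qquad
|\gamma|^{1-\theta-m},\qquad|\gamma|^{1-\theta-m}
$$
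respectively. By \eqref{nu} all of these are less than $1$. A
holomorphic function on $\tilde H$ is a power series in $y$, and
$|\alpha_j|<1$. So no non-zero section is invariant under $\Phi$.

If the highest pole order $m$ of the $\eta_i$ exceeded $m_0$, their
leading terms would glue to a non-zero section of $\cB|_H\otimes N^m$.
\end{proof}

\subsection{The comparison argument}

Let $g$ be a Hermitian metric on $Y\setminus H$ which, in the local
coordinates along $H$, is uniformly equivalent to $|dw/w|^2+|dy|^2$.
In estimates, $|w|$ may be read as the norm of the canonical section of
$\cO(H)$.

\begin{lem}\label{estimate}
Measured by $g$, smooth forms on $V$ are bounded, smooth
$(3,0)$-forms on $V$ are $O(|w|^\theta)$, and smooth vector fields on
$V$ are $O(|w|^{-\theta})$.
\end{lem}

\begin{proof}
Represent a point near $H$ with $y$ in a fixed compact subset of
$\tilde H$. Choose the branch of $\tau$ so that $|z|$ lies in a fixed
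compact subinterval of $(0,\infty)$. Then $\tau=O(|\log|w||)$, while
$I$ and $dI$ are $O(|w|)$. By \eqref{R},
$|e^{2\pi ib_j(I)\tau}|$ is comparable to $|w|^{\nu_j}$.
Differentiating \eqref{coord} gives
$$
d\zeta=b_0\,d\tau+o(1),\qquad
e^{-2\pi ib_j(I)\tau}dx_j=dy_j+2\pi ib_jy_j\,d\tau+o(1).
$$
So $g$ is uniformly equivalent to
$|d\zeta|^2+\sum|w|^{-2\nu_j}|dx_j|^2$. The claims now follow from
\eqref{nu}.
\end{proof}

\begin{prop}[comparison argument]\label{compare}
There are $S^1$-equivariant injections
$$
H^1(Y,\cO)\hookrightarrow H^1(V,\cO),\qquad
H^1(Y,\Omega^1_Y(\log H)\otimes K_Y)\hookrightarrow
H^1(V,\Omega^1_V\otimes K_V).
$$
\end{prop}

\begin{proof}
Call the two coefficient bundles $\cB_Y$ and $\cB_V$. They agree on
$Y\setminus H$. Let $\beta$ be a smooth $(0,k)$-form on $Y$ with values
in $\cB_Y$. Measured by $g$, it is bounded in the first case and
$O(|w|)$ in the second. Test forms on $V$ have values in
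$\cB_V^*\otimes K_V$, which is $K_V$ in the first case and $TV$ in the
second. By lemma~\ref{estimate}, and since $\theta>1/2$, the product of
$\beta$ with a test form is $O(|w|^{1-\theta})$ in both cases.

This bound is integrable for $g$, so $\beta$ is an $L^1$ form on $V$.
The cut-off functions $\chi(|w|/\varepsilon)$ have differentials of
bounded norm, supported on sets of bounded volume. Letting
$\varepsilon\to0$, we see that extension to $V$ commutes with
$\bar\partial$ in the sense of currents. This defines the two maps, and
they are equivariant.

Suppose that a closed $(0,1)$-form $\beta$ becomes exact on $V$. The
Green operator provides a primitive $u\in L^1(V)$. Locally on $Y$ write
$\beta=\bar\partial u_i$ with $u_i$ smooth. Then $u_i-u$ is holomorphic
off $H$. The metrics of $V$ and $Y$ are comparable up to powers of
$|w|$, so $w^m(u_i-u)$ is integrable on $Y$ for large $m$. Hence
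$u_i-u$ is meromorphic along $H$. The differences of these sections are
holomorphic, so by the polar part argument they have no poles. Thus $u$
is smooth on $Y$ and $\beta$ is exact there.
\end{proof}

\begin{cor}\label{log}
We have $h^1(Y,\cO)\le1$. The space $H^2(Y,TY(-\log H))$ has dimension
at most $1$ and contains only the weight $0$.
\end{cor}

\begin{proof}
Combine propositions~\ref{cohV} and~\ref{compare} with Serre duality.
\end{proof}

\subsection{The resonance argument}

Recall that $H^1(\tilde H,\cO)$ consists of Laurent series in the
monomials $y_1^{-a}y_2^{-b}$ with $a,b\geq1$. Put
$$
e_{a,b}=y_1^{-a}y_2^{-b}\partial_w\in H^1(\tilde H,N).
$$
By \eqref{vOmega}, the Lie derivative $\Lie_v$ multiplies $e_{a,b}$ by
$$
n(a,b)=\frac{ab_1+bb_2-1}{b_0},
$$
and $\Phi^*$ multiplies it by
$(\gamma\alpha_1^a\alpha_2^b)^{-1}=e^{2\pi i\,n(a,b)}$.

\begin{lem}\label{reslem}
For $a,b\ge1$, the number $n(a,b)$ is an integer only if
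$(a,b)=(1,\ell+1)$, and $n(1,\ell+1)=1$.
\end{lem}

\begin{proof}
Use \eqref{res}, the relation $b_1=\theta-b_2$, and the fact that $b_2$
is not real. For an integer $n$, the equation $n(a,b)=n$ is then
equivalent to
$$
b-a=n\ell,\qquad a\theta=1-n(1-\theta).
$$
If $n\ge1$, then $a\theta\le\theta$, so $a=n=1$. The case $n=0$ is
impossible because $1/2<\theta<1$. If $n<0$, then
$a\theta>|n|\ell\theta>2|n|>1+|n|(1-\theta)$, which is impossible too.
\end{proof}

\begin{prop}[resonance argument]\label{xi}\
\begin{enumerate}
\item The space $H^2(Y,TY)$ has dimension at most $2$, and its weights
lie in $\{0,1\}$.
\item There is a class $\xi\in H^1(Y,TY)$ of weight $1$ such that
$\bar\xi$ pulls back to $e_{1,\ell+1}$ on $\tilde H$.
\end{enumerate}
\end{prop}

\begin{proof}
The dual of $H^2(H,N)$ is $H^0(H,K_H\otimes N^{-1})$. This is spanned
by the $\Phi$-invariant monomials
$y_1^{a-1}y_2^{b-1}dy_1\wedge dy_2\otimes dw$ with $a,b\geq 1$. Such a
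monomial has weight $-n(a,b)$, and it is invariant exactly when
$n(a,b)\in\Z$. So $H^2(H,N)$ is a line of weight $1$. Now (1) follows
from corollary~\ref{log} and the sequence
\begin{equation}\label{logseq}
0\to TY(-\log H)\to TY\to N\to0 .
\end{equation}
The cyclic covering $\tilde H\to H$ gives an exact sequence
\begin{equation}\label{wang}
H^1(H,N)\to H^1(\tilde H,N)\xrightarrow{\ \Phi^*-1\ }H^1(\tilde H,N)
\to H^2(H,N).
\end{equation}
Hence $e_{1,\ell+1}$ comes from a class on $H$, and we may replace this
class by its component of weight $1$. By \eqref{logseq} and
corollary~\ref{log}, it lifts to a class of weight $1$ in $H^1(Y,TY)$.
\end{proof}

\section{Elimination of divisors and tensor fields}\label{sect:elim}

\subsection{The deformation}

\begin{prop}\label{family}
There is a holomorphic family $(Y_t)_{t\in\Delta}$ over a disk, with
$Y_0=Y$ and Kodaira--Spencer class $\xi$, such that
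$Y_{ct}\cong Y_t$ whenever $|c|=1$.
\end{prop}

\begin{proof}
Choose an $S^1$-invariant Hermitian metric on $Y$, with Green operator
$\mathbb G$. Let $\xi_1$ be the harmonic representative of $\xi$. The
equation
$$
\xi(t)=t\xi_1+\tfrac12\bar\partial^*\mathbb G[\xi(t),\xi(t)]
$$
has a convergent solution $\xi(t)=\sum t^n\xi_n$. It defines an
integrable structure if the harmonic part of $[\xi(t),\xi(t)]$ vanishes
\cite{Kur62}. By induction $\xi_n$ has weight $n$. So the coefficient
of $t^n$ in the bracket has weight $n\ge2$, and its harmonic part is
zero by proposition~\ref{xi}. The action of $c\in S^1$ pulls $\xi(t)$
back to $\xi(ct)$.
\end{proof}

\subsection{The elimination}

\begin{prop}\label{elim}
Let $t\ne0$, let $\rho$ be reduced and let $s\in\C$. If
$$
H^0(Y_t,\rho(TY_t)\otimes K_{Y_t}^s)\neq0,
$$
then $\rho$ is trivial and $s=0$. In particular, $K_{Y_t}$ is
non-trivial.
\end{prop}

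\begin{proof}
For fixed $\rho$ and $s$, the set of parameters for which this space is
non-zero is analytic in $\Delta$. By proposition~\ref{family} it
contains a circle, so it is all of $\Delta$. The direct image on
$\Delta$ therefore has positive rank. Dividing a section by a power of
$t$, we obtain one whose restriction $\sigma$ to $Y$ is non-zero. By
lemma~\ref{tensorY} we may assume that $\rho=\Sym^k$ and
$\sigma=v^k\Omega^s$. Since $v$ has no zeros in codimension one,
$\Omega^s$ is a meromorphic section of $K^s_Y$ whose divisor is
supported on $H$.

Represent $\xi$ by a \v Cech cocycle $(\xi_{ij})$. As $\sigma$ extends
to first order, the cocycle $(\Lie_{\xi_{ij}}\sigma)$ is a coboundary.
Dividing by $\Omega^s$, we get
\begin{equation}\label{cob}
s\,(\dv\xi_{ij})\,v^k+k\,v^{k-1}[\xi_{ij},v]=\sigma_j-\sigma_i ,
\end{equation}
where the $\sigma_i$ are meromorphic sections of $\Sym^kTY$ with poles
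only along $H$.

If $k=0$, put $\eta_i=\sigma_iv$. If $k\ge1$, the $\sigma_i$ glue to a
section of $\Sym^kTY/(v^{k-1}\cdot TY)$ over $Y\setminus(H\cup F)$.
Its pull-back to $P\setminus P_p$ extends to $P$, so it vanishes by
lemma~\ref{tensorP}(2). Hence $\sigma_i=v^{k-1}\eta_i$. The vector
fields $\eta_i$ extend across the curve $F$, and they are meromorphic
along $H$ because $v$ has no zero there. In both cases \eqref{cob}
gives
\begin{equation}\label{cob2}
s\,(\dv\xi_{ij})\,v+k\,[\xi_{ij},v]=\eta_j-\eta_i .
\end{equation}

By \eqref{vOmega}, $\dv\xi_{ij}$ differs from
$(\theta-1)\,\xi_{ij}(w)/w$ by a holomorphic function. So the left side
of \eqref{cob2} has at most a simple pole. By the polar part argument
the same is true of the $\eta_i$. Taking polar parts, we obtain
$$
s\,(\theta-1)\;v\otimes\bar\xi=0\qquad\text{in }H^1(H,TY|_H\otimes N).
$$
Pull this class back to $\tilde H$ and take its
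$\partial_{y_2}$-component. The result is
$$
-s\,(\theta-1)\,\frac{b_2}{b_0}\;y_1^{-1}y_2^{-\ell}\in H^1(\tilde H,\cO).
$$
This monomial is a non-zero class, so $s=0$.

Now the $\eta_i$ are holomorphic, again by the polar part argument.
Thus \eqref{cob2} says that $k[\xi,v]=0$ in $H^1(Y,TY)$. But
$[v,\xi]=\xi\neq0$, and so $k=0$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{main}, parts (1) and (2)]
Let $X=Y_t$ for small $t\ne0$. It is diffeomorphic to $Y$, hence to
$S^6$. By corollary~\ref{log} and semicontinuity, $h^1(X,\cO)\le1$.
Since $K_X$ is non-trivial, every line bundle on $X$ has the form
$K_X^s$. Proposition~\ref{elim} now gives (2). It also shows that no
non-trivial line bundle has a non-zero section, which is (1).
\end{proof}

\section{Proof of rigidity}\label{sect:rigid}

The structure $Y$ can also be deformed by varying $q$. This destroys
the resonance, and we show that it is incompatible with $\xi$ already
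at second order. Let $h\in H^1(Y,\cO)$ be the class of $\cO(H)$, and
put $\kappa=h\cdot v\in H^1(Y,TY)$.

\begin{lem}\label{bracket}
The class $[\kappa,\xi]\in H^2(Y,TY)$ is non-zero.
\end{lem}

\begin{proof}
It is represented by the cocycle
$$
[h_{ij}v,\xi_{jk}]=h_{ij}[v,\xi_{jk}]-\xi_{jk}(h_{ij})\,v .
$$
The last term is tangent to $H$, and $[v,\xi]=\xi$. So the image of the
class in $H^2(H,N)$ is $h|_H\cup\bar\xi$.

The space $H^1(H,\cO)$ of a Hopf surface is spanned by the class of the
covering $\tilde H\to H$. We have $h|_H\ne0$, because $N$ is
non-trivial by proposition~\ref{polar}. Cup product with the class of
the covering is, up to sign, the composition of the first and the last
map in \eqref{wang}. It therefore suffices to see that $e_{1,\ell+1}$
is not in the image of $\Phi^*-1$. This holds because $\Phi^*$
preserves the coefficient of $e_{1,\ell+1}$ in every Laurent series.
\end{proof}

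\begin{proof}[Proof of theorem~\ref{main}, part (3)]
By lemma~\ref{tensorY}, $h^0(Y,TY)=1$ and
$h^3(Y,TY)=h^0(Y,\Omega^1_Y\otimes K_Y)=0$. Riemann--Roch gives
$\chi(Y,TY)=c_3(Y)/2=1$. Together with proposition~\ref{xi} this yields
$$
h^1(Y,TY)=h^2(Y,TY)\le2 .
$$
For small $t$, the cohomology of $TY_t$ is computed by a complex
$$
H^0(Y,TY)\xrightarrow{\ d_t\ }H^1(Y,TY)\xrightarrow{\ d_t\ }H^2(Y,TY)\to0
$$
which is holomorphic in $t$, with $d_t=\pm t[\xi,\,\cdot\,]+O(t^2)$.
This is the minimal complex for the direct image of the relative
tangent bundle. Since $[\xi,v]\ne0$ and $[\xi,\kappa]\ne0$, both
differentials have rank at least $1$ for small $t\ne0$. Hence
$H^1(Y_t,TY_t)=0$.
\end{proof}

It remains to prove lemmas~\ref{saddle} and~\ref{nf}.

\section{Proofs of the two lemmas on the K3 automorphism}\label{sect:local}

\subsection{Proof of the saddle point lemma}

By Newton's identities, the $k$-th powers of the roots of the Salem
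polynomial have sum $1,-1,3$ for $k=1,2,4$. For $x^4-x^2+1$ the sums
are $0,2,-2$. So $G$, $G^2$ and $G^4$ all have Lefschetz number $3$.
Their fixed points are isolated, and the multiplicity of a fixed point
cannot drop under iteration. Hence the three maps have the same fixed
points $p_1,p_2,p_3$, listed with multiplicity.

Fix a square root $\delta^{1/2}$, and write the eigenvalues of $dG$ at
$p_j$ as $\delta^{1/2}\mu_j^{\pm1}$. Put
$$
u_j=\mu_j+\mu_j^{-1},\qquad c=\delta^{1/2}+\delta^{-1/2},\qquad
r=\delta+\delta^{-1},
$$
so that $r^2=3$ and $c^2=2+r$. Suppose first that the fixed points are
simple. The holomorphic Lefschetz formula
$\sum_j\det(1-dG^k_{p_j})^{-1}=1+\delta^{-k}$ for $k=1,2,4$ reads
\begin{equation}\label{AB}
\sum_j\frac1{c-u_j}=c,\qquad\sum_j\frac1{c^2-u_j^2}=r,\qquad
\sum_j\frac1{3-(u_j^2-2)^2}=1 .
\end{equation}
Let $R(x)=\prod(x-u_j)$ and $Q(y)=\prod(y-u_j^2+2)$. By partial
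fractions, \eqref{AB} gives
\begin{equation}\label{RQ}
R'(c)=cR(c),\qquad R'(-c)=c(1-2r)R(-c),\qquad Q'(\pm r)=\pm rQ(\pm r).
\end{equation}

These identities hold for multiple fixed points as well. The
contribution of such a point is then a Grothendieck residue
\cite{Tol73}, which is continuous under perturbation. In coordinates
with $\omega=dx_1\wedge dx_2$, add a small generic constant vector to
$G$. The Jacobian remains $\delta$, and the point splits into simple
fixed points of the perturbed map. By the equality of multiplicities,
these are all the nearby fixed points of its second and fourth
iterates, and they are simple for those too. So \eqref{AB} holds for
the perturbed points up to errors that tend to zero, and \eqref{RQ}
follows in the limit.

The last two equations in \eqref{RQ} say that $Q(y)=y^3-ey^2+e$ for
some number $e$. Write $R(x)=x^3-e_1x^2+(m-2)x-e_3$. The first two
equations are linear in the coefficients and give
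$$
ce_1=-\tfrac12(5+3r)\,m,\qquad ce_3=\tfrac12(11+7r)\,m-1-r .
$$
Substituting into $Q(x^2-2)=x^2(x^2+m-2)^2-(e_1x^2+e_3)^2$, we find
$$
0=Q'(0)=m\bigl((3+r)m-2r\bigr),\qquad e=Q(0)=2m^2-\tfrac12(m-2)^2 .
$$
So either $m=0$ and $e=-2$, or $m=r-1$ and $e=2-r$.

If $|\mu_j|=1$ for all $j$, then all roots of $Q$ lie in $[-2,2]$. But
for $e=-2$ and for $e=2-\sqrt3$ the discriminant $e^2(4e^2-27)$ is
negative. For $e=2+\sqrt3$ we have $Q(2)=8-3e<0$, so there is a root
greater than $2$. Hence some $|\mu_j|\ne1$, which proves
lemma~\ref{saddle}.\qed

\subsection{Proof of the normal form}

In this subsection put $h=x_1x_2$, and say that $x_1^ix_2^j$ has
\emph{type} $i-j$.

\subsubsection{Moser's theorem}
Let $T$ be an area-preserving germ with linear part
$\mathrm{diag}(\lambda,\lambda^{-1})$, where $|\lambda|<1$. By Moser's
theorem \cite{Mos56} there are coordinates, with the same area form, in
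which
\begin{equation}\label{moser}
T(x)=\bigl(\Lambda(h)x_1,\ \Lambda(h)^{-1}x_2\bigr).
\end{equation}
The theorem is usually stated for real maps, so we recall the proof. It
works over $\C$.

Write $T$ as its linear part plus $(T_1,T_2)$. There is a formal change
of coordinates $\psi=(x_1+u_1,\,x_2+u_2)$ which conjugates $T$ to the
form $(\Lambda(h)x_1,\Lambda'(h)x_2)$, such that $u_1$ has no terms of
type $1$ and $u_2$ has none of type $-1$. The normal form preserves the
type $0$ part $J_0(h)\,dx_1\wedge dx_2$ of the transformed area form.
It therefore preserves $\int_0^hJ_0$, and so $\Lambda\Lambda'=1$.
Sorting the conjugacy equation by type $k$ gives
$$
(\Lambda^k-\lambda)\,u_{1,k}=(T_1\circ\psi)_k\quad(k\ne1),\qquad
(\Lambda-\lambda)\,x_1=(T_1\circ\psi)_1,
$$
together with the analogous equations for $u_2$ and
$\Lambda^{-1}-\lambda^{-1}$.

Let a hat denote the series obtained by taking absolute values of the
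coefficients and setting $x_1=x_2=x$. Put
$$
Z=\widehat{\Lambda-\lambda}+\widehat{\Lambda^{-1}-\lambda^{-1}}
+(\hat u_1+\hat u_2)/x .
$$
By the geometric series, each $(\Lambda^k-\lambda^{\pm1})^{-1}$ with
$k\ne\pm1$ is majorized by $A/(1-AZ)$, with $A$ independent of $k$.
The $T_j$ vanish to second order. So, after enlarging $A$, the series
$Z$ is majorized by
$$
\frac{A\,x\,(2+Z)^2}{(1-AZ)\,\bigl(1-Ax(2+Z)\bigr)} .
$$
By the implicit function theorem $Z$ converges. Finally, the density of
the area form is invariant under \eqref{moser}, so it is a function of
$h$. A substitution $x_1\mapsto c(h)x_1$ makes it equal to $1$.

\subsubsection{Normalization of $G$ and $\varphi$}
Apply this to $T=G^{-12}$. On every space of jets, the semisimple part
of \eqref{moser} is its linear part, and $G$ commutes with it. Hence
$G(x)=(A_1(h)x_1,A_2(h)x_2)$. The Jacobian of this map is the
derivative of $hA_1A_2$, so $A_1A_2=\delta$. The substitution
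$(c(h)x_1,c(h)^{-1}x_2)$ multiplies $A_1$ by $c(\delta h)/c(h)$. With
it we remove from $\log A_1$ all powers $h^k$ with $12\nmid k$.

In a local frame of $L$, the map $\varphi$ multiplies $z$ by
$e^{2\pi iB(x)}$. A change of frame alters $B$ by a coboundary
$u\circ G-u$. Split $B$ into its parts of positive, negative and zero
type,
$$
B=B_+(x_1,h)+B_-(x_2,h)+B_0(h).
$$
The map $G$ contracts $x_2$ and rotates $h$, so
$\sum_{k\ge0}B_-\circ G^k$ converges near $0$. Likewise
$\sum_{k\ge1}B_+\circ G^{-k}$ converges. Thus $B_\pm$ are coboundaries.
So is the sum of the terms $h^k$ of $B_0$ with $12\nmid k$. This proves
lemma~\ref{nf} and completes the proof of theorem~\ref{main}.\qed

\section{Some further remarks}

\begin{prop}
The manifold $X$ has the following further properties.
\begin{enumerate}
\item $h^1(X,\cO)=1$, $h^2(X,\cO)=0$ and $h^2(X,TX)=1$.
\item The Kodaira dimension of $X$ is $-\infty$.
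\item $X$ contains a smooth rational curve with normal bundle
$\cO(-1)^{\oplus2}$.
\item $Y$ is a limit of manifolds biholomorphic to $X$.
\end{enumerate}
\end{prop}

\begin{proof}
The first two statements follow from section~\ref{sect:elim},
theorem~\ref{main} and the equations $\chi(X,\cO)=0$, $\chi(X,TX)=1$.
From $(L+C)^2=L^2$ we get $L\cdot C=1$. So the normal bundle
$(G^*L\oplus L^{-1})|_C$ of $F$ is $\cO(-1)^{\oplus2}$, and $F$
persists under small deformations. By rigidity, the family $(Y_t)$ is
locally trivial over a small punctured disk, which gives (4).
\end{proof}

In view of (3), the statements (A) and (B) hold on $X$ although the
hypothesis under which they were studied in \cite{HKP00,Pet26} does
not. Whether $S^6$ has a complex structure without curves remains open.
The construction depends on the integer $\ell$, and we do not know
whether different values give different manifolds $X$. Nor do we know
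whether the discrete group $\mathrm{Aut}(X)$ is finite.

\end{document}
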